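\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfK}{\mathbf K}
\newcommand{\Lz}{\Lambda_{\geq 0}}
\newcommand{\Lp}{\Lambda_{>0}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{$C^0$ continuity of barcodes in Floer theory}
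\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, on every closed symplectic manifold, the barcode of a Hamiltonian diffeomorphism is locally Lipschitz for the $C^0$ distance, and hence is defined for Hamiltonian homeomorphisms. In general we use rational coefficients and work on the mod $2$ homology cover, which is the manifold itself if $H^1(M;\bZ/2)=0$. For monotone and Calabi--Yau manifolds we also work over $\bF_2$, with no cover and no virtual counts. The estimate comes from the same estimate for a conjugation invariant norm, which is the spectral norm in the Calabi--Yau case. It solves the displaced discs problem with no assumption on the symplectic class. The proof uses a strictly functorial model for Floer cochains with support to attach a local system of lines to a sequence of maps converging uniformly to the identity, and then shows that this local system is trivial.
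\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Floer theory and the uniform topology}

Let $(M,\omega)$ be a closed connected symplectic manifold, with a Riemannian distance $d$. The quantitative invariants of Floer theory are Lipschitz for Hofer's metric almost by construction. It is much less clear that they should be continuous for the distance
\[
d_{C^0}(\phi,\psi)=\max_{x\in M}d(\phi(x),\psi(x)),
\]
which controls neither the derivative of a map nor a Hamiltonian generating it. Such continuity is what allows one to apply Floer theory to the group $\overline{\Ham}(M)$ of \emph{Hamiltonian homeomorphisms}, the closure of $\Ham(M)$ in the homeomorphism group.

The $C^0$ continuity of the spectral norm was proved by Viterbo for Euclidean space \cite{Vit}, by Seyfaddini for closed surfaces \cite{Sey1}, by Buhovsky, Humili\`ere and Seyfaddini for symplectically aspherical manifolds \cite{BHS}, by Shelukhin for projective spaces \cite{She}, and by Kawamoto for negatively monotone manifolds \cite{Kaw}. In these cases the continuity of barcodes follows from an inequality of Kislev and Shelukhin \cite{KS}; for surfaces it is also due to Le Roux, Seyfaddini and Viterbo \cite{LSV}. To our knowledge, the continuity of barcodes on other manifolds has remained open, even for general monotone ones.

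The difficulty is caused by spheres. The method of \cite{BHS} reduces the problem to a map whose fixed points are the critical points of a small Morse function, and then compares their actions. These actions are only known modulo the periods $\omega(\pi_2(M))$. When the periods are discrete, one learns that the spectral norm of a $C^0$ small map is close to some period \cite{Kaw}. When they are dense, one learns nothing. We shall not compare actions at all: instead, we count the bars.

\subsection{Barcodes and the reduced spectral norm}

We work in either of the following two settings.
\begin{itemize}
\item[(Q)] The manifold $M$ is arbitrary, the ground field is $\Bbbk=\bQ$, and $\hat M\to M$ is the connected cover with deck group $H_1(M;\bZ/2)$.
\item[(F)] We have $c_1(M)=\tau[\omega]$ on $\pi_2(M)$ for some $\tau\geq0$, the ground field is $\Bbbk=\bF_2$, and $\hat M=M$.
\end{itemize}
\emph{Hamiltonians on $M$ are always lifted to $\hat M$ before Floer theory is applied.} Let $\Lambda$ be the universal Novikov field over $\Bbbk$, with formal variable $T$, valuation ring $\Lz$ and maximal ideal $\Lp$. We write $\phi_H$ for the time-$1$ map of $H$, and $\bar H_t=-H_{1-t}$ for the reversed Hamiltonian.

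For non-degenerate $H$, the Floer complex $CF(H)$ is the free $\Lz$-module on the contractible $1$-periodic orbits, with solutions weighted by their topological energy. Its homology has the form
\begin{equation}\label{eq:normal}
HF(H)\cong\Lz^{\,b}\oplus\bigoplus_i\Lz/T^{\beta_i(H)},\qquad \beta_1(H)\geq\beta_2(H)\geq\cdots,
\end{equation}
where $b$ is the total Betti number. The sequence $\beta_i(H)$, continued by zeros, is the \emph{barcode} of $H$ over $\Lambda$ \cite{UZ}. Its first term is the boundary depth.

Inverting $T$ maps $HF(H)$ onto a lattice $I(H)$ in quantum cohomology $QH=H^*(\hat M;\Lambda)$. The spectral invariant of a non-zero class $a$ is
\[
\rho(a,H)=\sup\{r : T^{-r}a\in I(H)\}.
\]
The numbers $\beta_i$ and $\rho$ are Lipschitz in $H$, and so extend to degenerate Hamiltonians. The spectral norm of $H$ is $\gamma(H)=-\rho(1,H)-\rho(1,\bar H)$.

\begin{defin}
The \emph{reduced spectral norm} of $H$ is
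\[
\nu(H)=\inf_{a\in QH^\times}\big(-\rho(a,H)-\rho(a^{-1},\bar H)\big),
\]
where $a$ runs over the invertible elements of quantum cohomology.
\end{defin}

For comparison, the usual spectral norm of a diffeomorphism is the infimum of $\gamma$ over generating Hamiltonians, which amounts to allowing only Seidel elements for $a$.

\subsection{Statement of results}

Our main result is proved in Section \ref{sec:proof-main}.

\begin{thm}\label{thm:main}
In each of the settings \textup{(Q)} and \textup{(F)}, there are constants $C,\delta>0$ such that
\[
\nu(H)\leq C\,d_{C^0}(\phi_H,\id)
\]
for every Hamiltonian $H$ on $M$ with $d_{C^0}(\phi_H,\id)\leq\delta$.
\end{thm}

No assumption is made on the isotopy generated by $H$. The next result explains why $\nu$ is the relevant quantity.

\begin{thm}\label{thm:barcodes}
The function $\nu$ descends to a non-degenerate conjugation invariant norm on $\Ham(M)$, which is bounded above by Hofer's norm. Whenever $d_{C^0}(\phi,\psi)\leq\delta$, we have, for every $i$,
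\[
|\beta_i(\phi)-\beta_i(\psi)|\leq\nu(\psi\phi^{-1})\leq C\,d_{C^0}(\phi,\psi).
\]
In particular, $\nu$ and the barcode extend to continuous conjugacy invariants on $\overline{\Ham}(M)$.
\end{thm}

When quantum cohomology is $\bZ$-graded, its units play no role.

\begin{cor}\label{cor:CY}
If $c_1(M)$ vanishes on $\pi_2(M)$, then the spectral norm with coefficients in $\bF_2$ is locally Lipschitz for $d_{C^0}$.
\end{cor}

The \emph{displaced discs problem} of B\'eguin, Crovisier and Le Roux asks whether an arbitrarily $C^0$ small map can displace a ball of fixed capacity. It was solved for surfaces in \cite{Sey2}, for aspherical manifolds in \cite{BHS}, and for manifolds with discrete periods in \cite{Kaw}.

\begin{cor}\label{cor:discs}
Let $M$ be any closed connected symplectic manifold. There are $c,\delta>0$ such that each $h\in\overline{\Ham}(M)$ which displaces a symplectically embedded closed ball of capacity $r$ satisfies $d_{C^0}(h,\id)\geq\min(cr,\delta)$. Moreover, $\overline{\Ham}(M)$ has no dense conjugacy class.
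\end{cor}

\begin{rem}
We do not prove that the usual spectral norm is $C^0$ continuous in general. That would require comparing the unit $a$ supplied by Theorem \ref{thm:main} with a Seidel element. Nor do we remove the cover in setting (Q). It is used only to eliminate a character with values in $\{\pm1\}$, which is automatically trivial over $\bF_2$. Integral Floer theory on general manifolds \cite{BX} may therefore make it unnecessary, but we have not checked that it supplies the coherence used below.
\end{rem}

\begin{rem}
The facts about Floer theory that we use are listed in Section \ref{sec:floer}. In setting (F) they rest on classical transversality. In setting (Q) they rest on virtual counts, which we treat as a black box in the same way as \cite{MSV}.
\end{rem}

\subsection{Strategy for the proof of Theorem \ref{thm:main}}

The main tool is an idea of Abouzaid, Groman and Varolgunes \cite{AGV}. Instead of choosing Floer data, they take a homotopy colimit over all choices. Since the spaces of monotone data are contractible, the homotopy type is unchanged. The result, however, is strictly functorial for inclusions of supports and strictly equivariant for symplectomorphisms. We apply this to Floer cochains twisted by a $C^0$ small map, and we use both forms of strictness.

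Suppose that the time-$1$ maps of Hamiltonians $H_k$ converge uniformly to the identity. We reduce the complexes $CF(H_k)$ to a single complex over a field $\kappa$, in which short bars cancel and long bars survive. Its homology has dimension at least $b$, with equality exactly when all finite bars are short.

Strict functoriality allows us to restrict this complex to the members of a cover by convex balls. The restrictions satisfy descent, by the zero energy argument of Varolgunes \cite{Var}. They are also locally constant, because a $C^0$ small map cannot undo the displacement caused by a function with non-zero gradient. We obtain a local system $\cL$, and a spectral sequence from its cohomology to the reduced Floer homology. This is an analogue of the spectral sequence used by Fukaya, Seidel and Smith for nearby Lagrangians \cite{FSS}.

By the doubling trick of \cite{BHS}, we may assume that our maps are the identity near a point. This shows that $\cL$ has rank one. Considering iterates, we find that every power of $\cL$ has total cohomology of dimension at least $b$, which forces $\cL$ to have finite order. Strict equivariance then shows that it is trivial on the cover. The spectral sequence must therefore degenerate, and a constant section of $\cL$ lifts to the required unit.

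\subsection{Outline}

Section \ref{sec:floer} constructs the strict model. Section \ref{sec:support} defines the reduced cochains with support, and proves descent and local constancy. Section \ref{sec:local} studies the local system. The results stated above are proved in Section \ref{sec:proofs}, and two algebraic arguments are deferred to Appendix \ref{sec:algebra}.

\section{The Floer functor}\label{sec:floer}

In this section, $X$ denotes $\hat M$ or $\hat M\times\hat M$.

\subsection{Floer complexes}

We write $H*K$ for the Hamiltonian which runs through the flow of $H$ during the first half of the unit interval and that of $K$ during the second. Both flows are reparametrised in a fixed way to be stationary near the endpoints. Thus $\phi_{H*K}=\phi_K\phi_H$, and $H*K$ is monotone in each variable. All complexes are $\bZ/2$-graded.

We use the following standard properties. See \cite{FOOO,UZ,EP,Var,AGV}, and \cite[\S2]{MSV} for our conventions.

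\begin{enumerate}
\item[(F1)] \emph{Continuation.} A monotone homotopy from $H$ to $H'\geq H$ defines a chain map over $\Lz$, and families of such homotopies define coherent higher homotopies. Adding a function $c(t)\geq0$ of time alone does not change the complex, and the corresponding continuation map is multiplication by $T^{\int c}$.

\item[(F2)] \emph{Normal form.} The PSS maps identify $HF(H)\otimes\Lambda$ with $QH$, compatibly with continuation. The complex $CF(H)$ is a direct sum of $b$ copies of $\Lz$ and of two-term complexes whose differentials are powers of $T$.

\item[(F3)] \emph{Products.} A flat connection on the pair of pants defines a chain map
\[
CF(H)\otimes CF(K)\to CF(H*K).
\]
It is associative and compatible with continuation up to homotopy, and it induces the quantum product. Rotating the circle, reparametrising time, and contracting a concatenation $H*\bar H$ induce equivalences compatible with these structures. In particular,
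\[
\rho(aa',H*K)\geq\rho(a,H)+\rho(a',K),\qquad\rho(a,0)=\val(a).
\]

\item[(F4)] \emph{K\"unneth formula.} The quantum cohomology of a product is the tensor product of the quantum cohomologies, and $I(H\oplus K)=I(H)\otimes I(K)$.

\item[(F5)] \emph{Zero energy.} Modulo $\Lp$, only solutions of energy zero contribute, and these are horizontal sections. So the differential vanishes modulo $\Lp$, and continuation maps and their homotopies preserve the underlying loop of a generator. A continuation map takes an orbit $x$ to $\pm x$ modulo $\Lp$ if the two Hamiltonians agree near $x$. It takes $x$ to zero modulo $\Lp$ if they differ somewhere along $x$.

Suppose that, near a common fixed point $x$, both $\phi_H$ and $\phi_K$ agree with the time-$1$ map of one $C^2$ small function having a non-degenerate minimum at $x$. Then $x\cdot x\equiv\pm x$ modulo $\Lp$.
\end{enumerate}

In the last statement, the horizontal section through $x$ is the only solution of energy zero with these inputs. Its linearised operator is injective by the energy identity. It has index zero because all three orbits are modelled on minima, and so it is regular.

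A \emph{monotone cube} is a family of Hamiltonians $H^I$, indexed by the subsets of a finite set and increasing in $I$. If its vertices are non-degenerate, it determines a homotopy coherent cube of Floer complexes. We call a cube of complexes \emph{acyclic} if its total complex is. The following argument is due to Varolgunes \cite[\S4]{Var}.

\begin{lem}\label{lem:cube}
Consider a monotone cube of non-degenerate Hamiltonians. Suppose that, for each orbit $x$ of each vertex, there is a direction of the cube such that the two ends of every edge in that direction agree near $x$. Then the cube of Floer complexes is acyclic.
\end{lem}

\begin{proof}
By (F5), the total complex modulo $\Lp$ is a direct sum of cubes indexed by loops. In each summand, all edges in some direction are isomorphisms, so the summand is acyclic. A finitely generated free complex over a local ring is contractible if its reduction is acyclic.
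\end{proof}

\subsection{A strictly functorial model}

Let $\cF$ be the category of Floer data of \cite[\S3]{AGV}, restricted to cylinders whose ends are not rotated. Its objects are pairs $(H,J)$ with $H$ non-degenerate. Its morphisms form cubical sets of possibly broken monotone continuation data, and $CF$ is a functor on the associated differential graded category. In setting (F), we use the subcategory of regular data.

If $H\leq H'$ are distinct, the space of morphisms from $(H,J)$ to $(H',J')$ is contractible. Indeed, the unbroken monotone homotopies form a convex set, the choice of almost complex structures is contractible, and broken data can be glued as in \cite[\S2.3]{AGV}.

\begin{defin}
For a continuous function $H$ on $S^1\times X$, let $SC(H)$ be the bar construction model for the homotopy colimit of $CF$ over the full subcategory of $\cF$ on the objects $(H',J')$ with $H'<H$.
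\end{defin}

This is the construction of \cite[\S1.5]{AGV}, with the indicator function of a compact set replaced by $H$, and without completion. It is a complex of free modules. An inequality $H\leq H'$ gives an inclusion $SC(H)\subset SC(H')$, so a monotone cube gives a strictly commutative cube of complexes. Symplectomorphisms act strictly, and respect these inclusions.

\begin{prop}\label{prop:strict}
\begin{enumerate}
\item For a monotone cube $H^\bullet$ of non-degenerate Hamiltonians, the cube $SC(H^\bullet)$ is quasi-isomorphic to $CF(H^\bullet)\otimes\Lp$.
\item If $H\leq H'\leq H+c$, then $T^{2c}$ annihilates the homology of the cone of $SC(H)\to SC(H')$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H_j<H$ be a strictly increasing sequence of non-degenerate Hamiltonians converging uniformly to $H$. Every object below $H$ has a contractible space of morphisms to $H_j$ once $j$ is large. The cofinality argument of \cite[\S\S5.7--5.8]{AGV} therefore identifies $SC(H)$ with the homotopy colimit of the $CF(H_j)$.

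For (1), choose coherent data for the Hamiltonians $H^I-1/j$ by shifting those chosen for $H^\bullet$. This diagram maps to $SC(H^\bullet)$, and the induced map from its homotopy colimit over $j$ is a quasi-isomorphism at each vertex. The transition maps are powers of $T$ by (F1), so this homotopy colimit is $CF(H^\bullet)\otimes\Lp$.

For (2), consider the maps
\[
SC(H'-c)\to SC(H)\to SC(H')\to SC(H+c).
\]
By (F1), each composition of two consecutive maps is identified on homology with $T^c$. Hence $T^c$ annihilates the kernel and the cokernel of the middle map on homology.
\end{proof}

\section{Reduced cochains with support}\label{sec:support}

From now on, $X=\hat M\times\hat M$, and $G$ is the deck group of $X\to M\times M$. We use the lift of a compatible metric on $M\times M$. We write $b$ for the total Betti number of $X$.

\subsection{The residue field}

Fix positive numbers $\delta_k\to0$, and a non-principal ultrafilter on the natural numbers. Statements about $k$ are understood to hold for almost all $k$ with respect to this ultrafilter.

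In the ultrapower of $\Lambda$, consider the subring $\cO$ of sequences $\lambda_k$ satisfying $\val(\lambda_k)\geq-C\delta_k$ for some constant $C$. It is a valuation ring, whose maximal ideal is defined by the condition $\val(\lambda_k)/\delta_k\to\infty$. Let $\kappa$ be its residue field. Thus $T^{\delta_k}$ is invertible in $\kappa$, whereas $T^c$ vanishes in $\kappa$ for each fixed $c>0$.

The \emph{reduction} $[D_k]$ of a sequence of $\Lz$-modules or complexes is obtained by forming the ultraproduct and extending scalars to $\kappa$. This is an additive functor, so it preserves cones and homotopies. The next result is proved in Appendix \ref{sec:algebra}.

\begin{lem}\label{lem:reduction}
\begin{enumerate}
\item If the complexes $D_k$ are torsion free, and their homology is annihilated by $T^{C\delta_k}$, then $[D_k]$ is acyclic.
\item The homology of $[CF(H_k)]$ has dimension at least $b$. Equality holds if and only if $\beta_1(H_k)=O(\delta_k)$, and in that case the homology is $[I(H_k)]$.
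\item The only roots of unity in $\kappa$ are $\pm1$.
\end{enumerate}
\end{lem}

\subsection{Admissible sequences}

A sequence $\bfH=(H_k)$ of Hamiltonians on $X$ is \emph{admissible} if
\[
d_k:=d_{C^0}(\phi_{H_k},\id)=o(\delta_k).
\]
Concatenations and reversals of admissible sequences are admissible. For a continuous function $f$ on $X$, or more generally for a sequence of functions, we set
\[
\sC(f)=[SC(H_k*f)].
\]
We write $\sH(f)$ for its homology, adding the subscript $\bfH$ when necessary.

By Proposition \ref{prop:strict} and Lemma \ref{lem:reduction}, a uniform change of size $O(\delta_k)$ in the Hamiltonians does not affect $\sC(f)$, nor any finite cube of such complexes, up to quasi-isomorphism. We may therefore compute with the ordinary Floer complexes of arbitrarily small non-degenerate perturbations. We do so without further comment, always perturbing $H_k$ and keeping $f$ fixed.

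For $f\leq f'$, let $Q(f,f')$ be the cone of $\sC(f)\to\sC(f')$.

\begin{lem}\label{lem:shift}
For each constant $c>0$, the maps $\sC(f)\to\sC(f+c)$ and $Q(f,f')\to Q(f+c,f'+c)$ vanish on homology.
\end{lem}

\begin{proof}
The first map is identified with $T^c$, which is zero in $\kappa$. For the second, apply the first statement twice with the constant $c/2$, using the long exact sequence of the cone.
\end{proof}

Call a smooth function $f$ \emph{small} if, up to an additive constant, its $C^2$ norm is less than a sufficiently small number depending only on the metric. Along a time-$1$ trajectory of such a function, $|df|$ varies by a factor of at most $2$. The distance between the endpoints is at least half the initial value of $|df|$.

The second half of a periodic orbit of $H_k*f$ is a trajectory of $f$ from $\phi_{H_k}(y)$ to $y$. We conclude that, if $f$ is small, then
\begin{equation}\label{eq:short}
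|df|\leq4d_k\quad\text{along the second half of every orbit of }H_k*f.
\end{equation}
In particular, this half of the orbit has length at most $4d_k$. This is the only way in which $C^0$ smallness enters the present section.

\subsection{Descent}

\begin{defin}
For a smooth function $g\geq0$, the \emph{reduced cochains with support} defined by $g$ are
\[
\cC(g)=\colim_{0<t<1}\sC(tg).
\]
We write $\cH(g)$ for their homology.
\end{defin}

This is strictly functorial in $g$, and $\cC(0)=\sC(0)$. If $g$ is everywhere positive, then $\cH(g)=0$ by Lemma \ref{lem:shift}. The reader should think of $\cC(g)$ as being supported on the zero set of $g$.

\begin{prop}\label{prop:descent}
Let $g_v\geq0$ be finitely many smooth functions, such that the interiors of their zero sets cover $X$ and all sums $g_I=\sum_{v\in I}g_v$ are small. Then the cube $I\mapsto\cC(g_I)$ is acyclic.
\end{prop}

\begin{proof}
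Fix $t$, and consider an orbit of some $H_k*tg_I$. By \eqref{eq:short} and the Lebesgue number lemma, its second half lies in the interior of the zero set of some $g_v$, once $k$ is large. The two ends of each edge in the direction $v$ then agree near this orbit. By Lemma \ref{lem:cube}, the cube $I\mapsto\sC(tg_I)$ is acyclic. The result follows because filtered colimits are exact.
\end{proof}

\subsection{Local constancy}

Fix $R>0$ such that $10R$ is less than the convexity and injectivity radii of $M\times M$. A \emph{well} at $x\in X$ is a smooth function $g\geq0$ which vanishes at $x$, is non-decreasing along geodesic rays from $x$ up to distance $3R$, and is positive outside the open ball $B(x,R)$. A sum of wells at $x$ is a well at $x$.

We write $\chi$ for a smooth non-decreasing function of the distance to $x$, which equals $0$ on $B(x,R)$ and $1$ outside $B(x,2R)$.

\begin{prop}\label{prop:wells}
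There is $\eta>0$, depending only on the metric and on $R$, with the following property. If $g\leq g'$ are wells at the same point, of $C^2$ norm at most $\eta$, then $\cC(g)\to\cC(g')$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
It suffices to show that, for $t<t'<1$, the map
\begin{equation}\label{eq:transition}
Q(tg,tg')\to Q(t'g,t'g')
\end{equation}
vanishes on homology. Choose $c>0$ with $c\chi\leq(t'-t)g$ and $\|c\chi\|_{C^2}\leq\eta$. Then \eqref{eq:transition} factors through the first of the maps
\[
Q(tg,tg')\to Q(tg+c\chi,tg'+c\chi)\to Q(tg+c,tg'+c).
\]
Their composition vanishes on homology by Lemma \ref{lem:shift}. It is therefore enough to prove that the second map is a quasi-isomorphism.

Let $r$ be the distance to the centre $x$, and let $w\geq0$ be a smooth function equal to $r^2$ on $B(x,3R)$. Let $\chi_k$ be a non-decreasing function of $r/\delta_k$, of fixed profile, which equals $0$ for $r\leq2\delta_k$ and $1$ for $r\geq3\delta_k$. Set
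\[
f_k=tg+\eta\,\delta_k\sqrt{w+\delta_k^2},\qquad f_k'=f_k+t\chi_k\,(g'-g).
\]
These functions differ from $tg$ and $tg'$ by $O(\delta_k)$, so we may use them instead. Their $C^2$ norms are bounded by a fixed multiple of $\eta$, because $g'-g$ and its differential vanish at $x$. If $\eta$ is small enough, the four functions
\[
f_k+c\chi,\qquad f_k'+c\chi,\qquad f_k+c,\qquad f_k'+c
\]
are thus all small.

The function $(1-\chi_k)g+\chi_kg'$ is radially non-decreasing on $B(x,3R)$, since $g\leq g'$. Hence all four functions have radial derivative at least $\eta\delta_k/2$ on the annulus $\delta_k\leq r\leq3R$. Since $d_k=o(\delta_k)$, Inequality \eqref{eq:short} shows that the second half of every orbit avoids this annulus. It lies either in $B(x,\delta_k)$, near which $f_k=f_k'$, or outside $B(x,3R)$, near which $\chi=1$. Lemma \ref{lem:cube} now shows that the square formed by the four functions is acyclic.
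\end{proof}

\section{The local system of an admissible sequence}\label{sec:local}

\subsection{The spectral sequence}

Choose finitely many closed balls of radius $R/3$ whose interiors cover $M\times M$, and let $Z_v$ be all their lifts to $X$. Choose, $G$-equivariantly, smooth functions $g_v\geq0$ with zero set $Z_v$, each of which is a convex non-decreasing function of the distance to the centre of $Z_v$ up to distance $4R$. Scale them so that $\sum_v\|g_v\|_{C^2}\leq\eta/4$.

By convexity, $g_I$ is a well at every point of $Z_I=\bigcap_{v\in I}Z_v$. The nerve of the cover is $G$-equivariantly homotopy equivalent to $X$. By Proposition \ref{prop:wells}, the assignment $I\mapsto\cH_{\bfH}(g_I)$ takes inclusions of simplices of the nerve to isomorphisms. It therefore defines a local system $\cL_{\bfH}$ of $\kappa$-vector spaces on $X$.

If $g$ is any sufficiently small well at a point of $Z_v$, the inequalities $g_v\leq g_v+g\geq g$ identify $\cH_{\bfH}(g)$ with a fibre of $\cL_{\bfH}$.

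\begin{prop}\label{prop:ss}
There is a convergent spectral sequence
\[
E_2=H^*(X;\cL_{\bfH})\Longrightarrow\sH_{\bfH}(0),
\]
whose edge map to $H^0(X;\cL_{\bfH})$ is given by restriction. In particular,
\begin{equation}\label{eq:count}
b\leq\dim\sH_{\bfH}(0)\leq\dim H^*(X;\cL_{\bfH}).
\end{equation}
If the Hamiltonians $H_k$ are lifted from $M\times M$, then $\cL_{\bfH}$ is pulled back from $M\times M$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:descent}, $\sC(0)$ is quasi-isomorphic to the total complex of the $\cC(g_I)$ with $I\neq\emptyset$. Filter this complex by the cardinality of $I$. The terms with $Z_I=\emptyset$ are acyclic, so the first page is the complex of simplicial cochains of the nerve with coefficients in $\cL_{\bfH}$. The first inequality in \eqref{eq:count} is Lemma \ref{lem:reduction}(2).

For the last statement, $G$ acts strictly on the entire cube. This gives an equivariant structure on $\cL_{\bfH}$, which descends because the action on the nerve is free.
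\end{proof}

\subsection{The rank}

Fix $x_0\in X$. We say that $\bfH$ is \emph{trivial near $x_0$} if $\phi_{H_k}$ is the identity on $B(x_0,5R)$. A well at $x_0$ is \emph{standard} if it has a non-degenerate minimum at $x_0$, has positive radial derivative on $B(x_0,5R)\setminus\{x_0\}$, and is sufficiently small in $C^2$. If $f$ is standard, then so is $f+c\chi$ for small $c>0$.

In this situation, $x_0$ is the only fixed point of $\phi_{H_k*f}$ in $B(x_0,5R)$, and it is non-degenerate. We make the remaining fixed points non-degenerate without changing $\phi_{H_k}$ on $B(x_0,4R)$. Below, congruences are taken modulo $\Lp$.

\begin{lem}\label{lem:rank}
Let $\bfH$ be admissible and trivial near $x_0$. Then $\cL_{\bfH}$ has rank one. Moreover, the following hold for a standard well $f$ and small $c>0$.
\begin{enumerate}
\item There are cochains $y_k\equiv x_0$ in $CF(H_k*(f+c\chi))$ whose reduction is a cocycle.
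\item If $z_k\equiv\pm x_0$ are cochains in $CF(H_k*f)$ whose reduction is a cocycle, then its image in $\cH(2f)$ is non-zero.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $c$ with $c\chi\leq f/2$. Put $V=\sH(f+c\chi)$ and $W=\sH(f)$, and identify $\sH(f+c)$ with $W$. The inequalities $f\leq f+c\chi\leq f+c$ give maps
\[
A\colon W\to V,\qquad A'\colon V\to W.
\]
Both compositions vanish by Lemma \ref{lem:shift}.

The map $W\to\cH(2f)$ factors through $A$. It is surjective, because the isomorphism $\cH(f)\to\cH(2f)$ factors through it. Its target is non-zero by \eqref{eq:count}, since $X$ is connected. Hence $A\neq0$, so that $A'$ is not injective, and we have a surjection
\begin{equation}\label{eq:surj}
W/A'V\longrightarrow\cH(2f)\neq0.
\end{equation}

We now examine the chain maps $A'_k$ inducing $A'$. Their source and target have the same generators: the orbit through $x_0$, if it is contractible, and orbits $q$ whose second halves lie in the interior of the set where $\chi=1$. By (F5), we have $A'_kq\equiv\pm q$ and $A'_kx_0\equiv0$. The generator $x_0$ must be present, as $A'$ would otherwise be an isomorphism.

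The cone of $A'_k$ is thus homotopy equivalent to a free complex of rank two. The dimensions of the kernel and cokernel of $A'$ therefore add up to at most $2$. Both are non-zero, so \eqref{eq:surj} is an isomorphism of lines. This proves that $\cL_{\bfH}$ has rank one.

The elements $x_0$ and $A'_kq$ form a basis of the target. Subtracting from $x_0$ a combination of the $q$, we obtain homogeneous cochains $y_k\equiv x_0$ with
\[
A'_ky_k=\lambda_kx_0
\]
for some scalars $\lambda_k$. The sequence $\lambda_k$ vanishes in $\kappa$, as $A'$ would otherwise be an isomorphism. In the parity opposite to that of $x_0$, the map $A'_k$ is invertible over $\Lz$. Since $A'_k(dy_k)=\lambda_k\,dx_0$, it follows that $dy_k$ is divisible by $\lambda_k$. This proves (1).

Let $\pi_k$ be the coefficient of $x_0$ in the basis $\{x_0,A'_kq\}$. On the image of $A_k'$, it takes values divisible by $\lambda_k$. The same holds on coboundaries, since every cochain of the opposite parity is in the image of $A'_k$. The reduction of $\pi_k$ thus defines a functional on $W/A'V$. If $z_k\equiv\pm x_0$, then $\pi_k(z_k)$ is a unit, so (2) follows from the isomorphism \eqref{eq:surj}.
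\end{proof}

\subsection{Products}

Let $\bfH$ and $\bfK$ be admissible, and let $f$ and $f'$ be non-negative multiples of one function $g$. Up to rotating the circle, $H_k*f$ is $f*H_k$. The product of $f*H_k$ with $K_k*f'$ has output $f*H_k*K_k*f'$, which is a rotation and reparametrisation of $H_k*K_k*(f+f')$. Property (F3) therefore gives products
\begin{equation}\label{eq:product}
\sH_{\bfH}(f)\otimes\sH_{\bfK}(f')\to\sH_{\bfH*\bfK}(f+f'),
\end{equation}
which are compatible with increasing the functions.

Passing to colimits, we obtain maps from $\cH_{\bfH}(g)\otimes\cH_{\bfK}(g)$ to $\cH_{\bfH*\bfK}(2g)$. For a small well $g$, the target is identified with $\cH_{\bfH*\bfK}(g)$ by Proposition \ref{prop:wells}. This defines a map of local systems
\begin{equation}\label{eq:mult}
\cL_{\bfH}\otimes\cL_{\bfK}\to\cL_{\bfH*\bfK}.
\end{equation}

\begin{lem}\label{lem:mult}
If $\bfH$ and $\bfK$ are trivial near $x_0$, then \eqref{eq:mult} is an isomorphism.
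\end{lem}

\begin{proof}
Both sides have rank one, so it suffices to show that the map is non-zero on one fibre. Let $f$ be a standard well, and put $g=f+c\chi$. Lemma \ref{lem:rank}(1) gives cochains congruent to $x_0$ in $CF(H_k*g)$ and $CF(K_k*g)$, whose reductions are cocycles. By (F5), their product in $CF(H_k*K_k*2g)$ is congruent to $\pm x_0$. By Lemma \ref{lem:rank}(2), applied to $\bfH*\bfK$ and the standard well $2g$, this product has non-zero image in $\cH_{\bfH*\bfK}(4g)$.
\end{proof}

\subsection{Triviality}

The following lemma is proved in Appendix \ref{sec:algebra}.

\begin{lem}\label{lem:character}
Let $\cL$ be a rank one local system over a field $\kappa$ on a finite connected complex $Y$. If
\[
\dim H^*(Y;\cL^{\otimes j})\geq\dim H^*(Y;\kappa)\qquad\text{for all }j\geq1,
\]
then $\cL$ has finite order.
\end{lem}

We can now prove the main result of this section.

\begin{prop}\label{prop:trivial}
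Let $\bfH$ be admissible, trivial near $x_0$, and lifted from $M\times M$. Then $\beta_1(H_k)=O(\delta_k)$, and the restriction map $\sH_{\bfH}(0)\to\cH_{\bfH}(g_v)$ is surjective for each $v$.
\end{prop}

\begin{proof}
The $j$-fold concatenation of $\bfH$ is admissible and trivial near $x_0$. By Lemma \ref{lem:mult}, its local system is $\cL_{\bfH}^{\otimes j}$. Inequality \eqref{eq:count} and Lemma \ref{lem:character} show that $\cL_{\bfH}$ has finite order.

By Proposition \ref{prop:ss}, $\cL_{\bfH}$ is the pullback of a character $\pi_1(M\times M)\to\kappa^\times$. This character has finite image on a subgroup of finite index, and hence has finite image. By Lemma \ref{lem:reduction}(3), it takes values in $\{\pm1\}$. In setting (F), it is therefore trivial. In setting (Q), its pullback is trivial because $X$ is the mod $2$ homology cover of $M\times M$.

Both inequalities in \eqref{eq:count} are thus equalities. The first equality gives the bound on $\beta_1$, by Lemma \ref{lem:reduction}(2). The second implies that the spectral sequence degenerates at $E_2$, so that the edge map is onto $H^0(X;\cL_{\bfH})\cong\cH_{\bfH}(g_v)$.
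\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

Suppose that the statement is false. Then there are Hamiltonians $F_k$ on $M$, with time-$1$ maps $\phi_k$, such that the distances $e_k=d_{C^0}(\phi_k,\id)$ satisfy
\[
e_k\leq1/k,\qquad\nu(F_k)>ke_k.
\]
Set $\delta_k=k^{-1/4}\min(\nu(F_k),k^{-1/2})$. Then $\delta_k\to0$, and
\begin{equation}\label{eq:scales}
e_k=o(\delta_k),\qquad\nu(F_k)/\delta_k\to\infty.
\end{equation}
After a small perturbation, we may assume that the $F_k$ are non-degenerate.

\smallskip
\emph{Step 1: doubling.} We follow \cite{BHS}. Choose a Darboux chart at a point $p\in M$. Let $S$ be a function on $M\times M$ which equals $\frac\pi4|z-z'|^2$ near $(p,p)$, and let $\theta^t$ be its flow. Near $(p,p)$, the map $\theta=\theta^1$ interchanges the two factors.

Put $\psi_k=\phi_k\times\id$. The path $\theta^t\psi_k\theta^{-t}\psi_k^{-1}$ is generated by
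\[
E_k=(S-S\circ\psi_k^{-1})\circ\theta^{-t},
\]
which has uniform norm $O(e_k)$. The time-$1$ map of $(F_k\oplus\bar F_k)*E_k$ is
\[
\Phi_k=\theta\psi_k\theta^{-1}\circ(\id\times\phi_k^{-1}).
\]
It is at distance $O(e_k)$ from the identity. On a fixed neighbourhood of $(p,p)$, we have $\theta\psi_k\theta^{-1}=\id\times\phi_k$ for large $k$, so $\Phi_k$ is the identity there.

Let $H_k$ be the lift of this Hamiltonian to $X$. Its time-$1$ map differs by a deck transformation from the lift of $\Phi_k$ which is close to the identity. It has a fixed point, since its Floer homology is non-zero, so this deck transformation is trivial. Choose $R$ small enough, and let $x_0$ be a lift of $(p,p)$. Then $\bfH$ and its reversal $\bar\bfH$ both satisfy the hypotheses of Proposition \ref{prop:trivial}.

\smallskip
\emph{Step 2: an invertible product.} By Proposition \ref{prop:trivial}, there are classes
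\[
u\in\sH_{\bfH}(0)=[I(H_k)],\qquad u'\in\sH_{\bar\bfH}(0)=[I(\bar H_k)]
\]
with non-zero restrictions to $\cH_{\bfH}(g_v)$ and $\cH_{\bar\bfH}(g_v)$. By Lemma \ref{lem:mult}, their product also has non-zero restriction.

Contracting $\bfH*\bar\bfH$ identifies it with the zero sequence, so that $uu'$ lies in $\sH_{\mathbf0}(0)=H^*(X;\kappa)$. By Gromov compactness, all quantum corrections have valuation at least some $\hbar>0$. The product on this ring is therefore the cup product.

By \eqref{eq:product}, restriction to the line $\cH_{\mathbf0}(g_v)$ is a map of $H^*(X;\kappa)$-modules. Classes of positive degree are nilpotent, so they act by zero on this line, and hence restrict to zero. We conclude that \emph{the degree zero component of $uu'$ does not vanish in $\kappa$.}

\smallskip
\emph{Step 3: returning to $M$.} Up to reparametrisation, $H_k$ differs from $F_k\oplus\bar F_k$ by $o(\delta_k)$. After multiplication by $T^{C\delta_k}$, we may thus use (F4) to represent $u$ and $u'$ by elements
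\[
\sum_ia_i\otimes\tilde a_i\in I(F_k)\otimes I(\bar F_k),\qquad\sum_ja'_j\otimes\tilde a'_j\in I(\bar F_k)\otimes I(F_k).
\]
By (F3), all the products $a_ia_j'$ and $\tilde a_i\tilde a_j'$ lie in $H^*(\hat M;\Lz)$. By Step 2, the degree zero component of $\sum\pm a_ia_j'\otimes\tilde a_i\tilde a_j'$ has valuation $O(\delta_k)$. The same must hold for one of the terms. So there are $a\in I(F_k)$ and $a'\in I(\bar F_k)$, depending on $k$, such that
\[
aa'=\lambda+n,\qquad\lambda\in\Lz,\quad\val(\lambda)\leq C\delta_k,\quad n\in H^{>0}(\hat M;\Lz).
\]

Let $m=\dim M+1$. The $m$th cup power of $n$ vanishes, so its $m$th quantum power has valuation at least $\hbar$. For large $k$ we have $mC\delta_k<\hbar$. The geometric series for $(\lambda+n)^{-1}$ then converges, and its sum has valuation at least $-mC\delta_k$.

It follows that $a$ is invertible, with $a^{-1}=a'(\lambda+n)^{-1}$. By (F3),
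\[
\rho(a,F_k)\geq0,\qquad\rho(a^{-1},\bar F_k)\geq-mC\delta_k.
\]
Hence $\nu(F_k)\leq mC\delta_k$ for almost all $k$, which contradicts \eqref{eq:scales}. \qed

\subsection{Proof of Theorem \ref{thm:barcodes}}

The triangle inequality in (F3) shows that $\nu$ is non-negative and subadditive. It is symmetric by definition, and conjugation invariant because spectral invariants are. By Theorem \ref{thm:main}, it vanishes on Hamiltonians which generate loops, so it descends to $\Ham(M)$. Taking $a=1$ gives $\nu\leq\gamma$, and hence the bound by Hofer's norm. Non-degeneracy follows from the next result, since every map other than the identity displaces a ball.

\begin{lem}\label{lem:capacity}
If $\phi\in\Ham(M)$ displaces a symplectic ball of capacity $r$, then $\nu(\phi)\geq r/10$.
\end{lem}

\begin{proof}
Lift the ball and a Hamiltonian $H$ generating $\phi$ to $\hat M$. The lifted ball contains a ball $U$ of capacity $r/5$, which is displaced by a Hamiltonian isotopy supported in the larger ball. Let $K$ generate the commutator of this isotopy with the flow of $H$. Its time-$1$ map displaces $U$, so $\gamma(K)\geq r/5$ by the energy--capacity inequality \cite{Ush}.

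On the other hand, the commutator path is homotopic to the product of the flow of $\bar H$ with a conjugate of the flow of $H$. For each unit $a$, the triangle inequality therefore gives
\[
\rho(1,K)\geq\rho(a,H)+\rho(a^{-1},\bar H).
\]
The same bound holds for $\bar K$. Hence $\gamma(K)\leq2\nu(\phi)$.
\end{proof}

The bound on barcodes is obtained by the argument of \cite{KS}. Let $K$ generate $\phi$, and let $H$ generate $\psi\phi^{-1}$. Choose a unit $a$, and numbers $s>-\rho(a,H)$ and $s'>-\rho(a^{-1},\bar H)$. The classes $T^sa$ and $T^{s'}a^{-1}$ lift to $HF(H)$ and $HF(\bar H)$. Multiplication by these lifts defines maps
\[
HF(K)\to HF(K*H)\to HF(K).
\]
By associativity, their composition is $T^{s+s'}$, up to arbitrarily small errors in the exponent caused by non-degenerate perturbations.

Consequently, $T^{s+s'}$ times the torsion submodule of $HF(K)$ is a subquotient of the torsion submodule of $HF(K*H)$. The exponents in \eqref{eq:normal} cannot increase on passing to a subquotient, so
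\[
\beta_i(K)\leq\beta_i(K*H)+s+s'.
\]
Taking the infimum, and then reversing the roles of $\phi$ and $\psi$, gives the first inequality of the theorem. It also shows that $\beta_i$ depends only on the time-$1$ map. The second inequality is Theorem \ref{thm:main}, because $d_{C^0}(\psi\phi^{-1},\id)=d_{C^0}(\phi,\psi)$.

Both $\nu$ and the barcode are thus uniformly continuous, and so extend to $\overline{\Ham}(M)$. The extensions are conjugation invariant because the group operations are continuous. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:CY}]
We use setting (F). The Floer complexes are $\bZ$-graded with $T$ in degree $0$, so the lattices $I(H)$ are graded. The ring $QH$ is non-negatively graded, with $QH^0=\Lambda$.

If $a$ is a unit with degree zero component $\lambda$, then $\lambda\neq0$, and $a^{-1}$ has degree zero component $\lambda^{-1}$. Therefore
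\[
\rho(a,H)+\rho(a^{-1},\bar H)\leq\rho(\lambda,H)+\rho(\lambda^{-1},\bar H)=-\gamma(H).
\]
So $\nu=\gamma$, and Theorem \ref{thm:barcodes} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discs}]
We use setting (Q). Every Hamiltonian diffeomorphism sufficiently close to $h$ displaces the same closed ball. If $d_{C^0}(h,\id)<\delta$, then Lemma \ref{lem:capacity} and Theorem \ref{thm:main} give $r/10\leq C\,d_{C^0}(h,\id)$.

Finally, $\nu$ is a continuous, non-constant function on $\overline{\Ham}(M)$ which is constant on conjugacy classes. No conjugacy class can therefore be dense.
\end{proof}

\appendix

\section{Algebraic background}\label{sec:algebra}

\begin{proof}[Proof of Lemma \ref{lem:reduction}]
The ring $\cO$ is obtained from the ultrapower of $\Lz$ by inverting the element $(T^{\delta_k})$. Under the hypothesis of (1), the ultraproduct of the $D_k$ becomes acyclic after this localisation. Its terms and its modules of cycles are torsion free over the valuation ring $\cO$, hence flat. It therefore stays acyclic after tensoring with $\kappa$.

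For (2), use the normal form (F2). The summand with zero differential contributes $\kappa^b=[I(H_k)]$. If $\beta_1(H_k)=O(\delta_k)$, the complementary summand contributes nothing, by (1). Otherwise $T^{\beta_1(H_k)}$ vanishes in $\kappa$, and the summand of the longest bar contributes $\kappa^2$.

For (3), suppose that $\val(\lambda_k^N-1)/\delta_k\to\infty$. Then $\lambda_k=\zeta(1+y_k)$, where $y_k\in\Lp$ and $\zeta$ is a root of unity in $\Bbbk$. Thus $\zeta=\pm1$. In either characteristic, we have
\[
\val\big((1+y_k)^N-1\big)\leq N\val(y_k).
\]
Hence $y_k$ vanishes in $\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:character}]
We may assume that $\kappa$ is algebraically closed. Rank one local systems are the points of the algebraic group $\mathrm{Hom}(H_1(Y;\bZ),\kappa^\times)$. The Zariski closure $\Gamma$ of the positive powers of $\cL$ is a closed subsemigroup, and hence a subgroup.

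For each $p$, the function $V\mapsto\dim H^p(Y;V)$ is upper semicontinuous. The assumed inequality is therefore a closed condition, and holds for every $V\in\Gamma$.

Let $V$ be a sufficiently general point of the identity component of $\Gamma$. By semicontinuity, $\dim H^p(Y;V)\leq\dim H^p(Y;\kappa)$ for every $p$. Comparing total dimensions, we find that all these inequalities are equalities. In particular $H^0(Y;V)\neq0$, so that $V$ is trivial. The identity component of $\Gamma$ is thus a point, and $\Gamma$ is finite.
\end{proof}

\end{document}
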